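\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gmod}{g_{\mathrm{mod}}}

\begin{document}

\title{Surgery performed by Ricci flow at cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M'$ be obtained from a closed manifold $M$ by surgery on disjoint framed spheres of dimension and codimension at least two. We construct a Ricci flow on $M$ that pinches these spheres in isolated cylindrical singularities and then continues smoothly on $M'$. In particular, a bubble-sheet singularity can remove a handle from a four-manifold, and Ricci flow can turn the standard $7$-sphere into an exotic one.
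\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In dimension three, a local singularity of Ricci flow cuts the manifold along two-spheres. Higher dimensions offer many more singularity models, of which the simplest are the shrinking cylinders $\R^{p+1}\times S^q$, $q\ge2$. An isolated singularity of this kind is expected to perform the surgery
\begin{equation}\label{surgery}
D^{p+1}\times S^q\ \rightsquigarrow\ S^p\times D^{q+1}.
\end{equation}
The first case beyond the neckpinch is the four-dimensional ``bubble sheet'' $\R^2\times S^2$. Kim and Ozuch \cite{KO} list it among the four models expected for generic four-dimensional flows, and they record \eqref{surgery} as its believed effect.

\begin{quote}
\textbf{Question.} Can Ricci flow on a closed manifold pass through a singularity modeled on $\R^{p+1}\times S^q$, $p\geq1$, and thereby perform \eqref{surgery}? If so, which surgeries occur?
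\end{quote}

We show that all of them occur.

For $p=0$, Angenent and Knopf constructed rotationally symmetric neckpinches and found their profile \cite{AK04,AK07}. Angenent, Caputo, and Knopf continued these solutions past the singular time \cite{ACK}. They cap the singular metric at a scale $\omega$, control the slope of the warping function by barriers that do not degenerate with $\omega$, and let $\omega\searrow0$. That idea is the basis of the present paper.

The closest work for $p\ge1$ is Carson's. He constructed forward evolutions of singular doubly warped ``pinched discs'' and conjectured that such metrics are final-time limits of Type-I cylindrical singularities \cite{C17}. He then proved a stability theorem that allows these forward evolutions to be glued into other manifolds \cite{C18}. In both papers the singular metric is prescribed. Here it must be produced by a smooth flow on a given closed manifold, in general without symmetry.

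More is known for conical singularities. Stolarski realized asymptotically conical shrinkers as singularity models of closed flows \cite{St}. Angenent and Knopf found noncompact pairs of solitons that effect \eqref{surgery} when $p,q\ge2$ and $p+q\le8$ \cite{AK22}. Kim and Ozuch, using \cite{GS}, showed that the flow can blow down any sphere of self-intersection $\pm1$ in a closed four-manifold \cite{KO}. For mean curvature flow, the passage through nondegenerate cylindrical singularities is described by Sun, Wang, and Xue \cite{SWX}. Bamler and Lai have recently studied cylindrical Ricci flows by their \textsc{pde--odi} method \cite{BL}, which we do not use.

\medskip

The argument runs as follows. Section~\ref{sec:setup} describes a symmetric singular model and caps it off. Section~\ref{sec:ineq} shows that the curvatures involving $S^p$ remain of lower order. Section~\ref{sec:slope} constructs the barrier for the slope and deduces curvature bounds independent of $\omega$. Section~\ref{sec:nosym} supplies barriers for perturbations without symmetry, on both sides of the singular time. Section~\ref{sec:limit} selects the initial metric on $M$ and passes to the limit. The formation of the model singularity is proved in Appendix~\ref{app}.

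\begin{theorem}\label{main}
Let $M^n$ be a closed manifold, and let $S_1,\dots,S_k$ be disjoint embedded spheres with framed normal bundles, of dimensions $2\le q_i\le n-2$. Let $M'$ be the result of surgery on them. Put $M^\circ=M\setminus\bigcup S_i$ and $p_i=n-q_i-1$, and fix $N\geq1$.

There exist Ricci flows $(M,g^-(t):t_-\le t<0)$ and $(M',g^+(t):0<t\le t_+)$, a metric $g_0$ on $M^\circ$, and open embeddings $\iota^-:M^\circ\to M$ and $\iota^+:M^\circ\to M'$ such that $(\iota^\pm)^*g^\pm(t)\to g_0$ locally smoothly as $t\to0$. The completion of $(M^\circ,g_0)$ adds one point for each $S_i$, and both flows converge to it in the Gromov--Hausdorff sense.

\textbf{Before the singular time:} $|\Rm|\le C/|t|$, and the curvature blows up exactly off $\iota^-(M^\circ)$. At the $i$th singularity, $|t|^{-1}g^-(t)$ converges in the pointed smooth sense to the round cylinder $\R^{p_i+1}\times S^{q_i}$.

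\textbf{At the singular time:} near the $i$th added point,
\[
g_0=ds^2+\varphi(s)^2g_{S^{p_i}}+\psi(s)^2g_{S^{q_i}}+h,\qquad |h|=O(s^N),
\]
where, as $s\searrow0$,
\[
\varphi=[1+o(1)]\,s,\qquad \psi^2=[1+o(1)]\,\frac{q_i-1}{4}\,\frac{s^2}{|\log s|}.
\]

\textbf{After the singular time:} $|\Rm|\le C|\log t|/t$.
\end{theorem}

Thus pinched discs do arise as Carson predicted. The theorem also shows that Ricci flow through singularities need not simplify a manifold.

\begin{corollary}
Each of the following transitions is realized by a Ricci flow with one singular time.
\begin{enumerate}
\item From $W\#(S^2\times S^2)$ to $W$, for any closed four-manifold $W$.
\item From some simply connected manifold to any given closed connected orientable manifold of dimension $n\ge4$.
\item From the standard $S^7$ to any linear $S^3$-bundle over $S^4$, and in particular to Milnor's exotic spheres \cite{Mi}.
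\end{enumerate}
\end{corollary}

\begin{proof}
For (1), perform surgery on a factor $S^2$. For (2), kill the fundamental group of the given manifold by surgery on disjoint circles. The inverse surgeries take place on disjoint spheres of dimension $n-2$. For (3), write $S^7=(S^3\times D^4)\cup(D^4\times S^3)$ and frame $S^3\times\{0\}$ by the clutching map of the bundle.
\end{proof}

Our initial metrics are found by adjusting finitely many parameters. We do not prove that they fill an open set, or that the continuation is unique.

\section{Recovering from a pinched disc}\label{sec:setup}

\subsection{Evolution equations}
Fix $p\ge1$ and $q\ge2$. We consider metrics
\[
g=ds^2+\varphi^2g_{S^p}+\psi^2g_{S^q},
\]
where $s$ is arc length. Complete flows of bounded curvature keep this form, by uniqueness \cite{CZ}. Put $a=\varphi_s/\varphi$, $b=\psi_s/\psi$, and
\[
K_1=-a_s-a^2,\quad K_2=-b_s-b^2,\quad L_1=\varphi^{-2}-a^2,\quad L_2=\psi^{-2}-b^2,\quad J=ab.
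\]
The curvature operator is diagonal. The radial planes have curvatures $K_1,K_2$, the planes tangent to the spheres have curvatures $L_1,L_2$, and the mixed planes have curvature $-J$. We use $L_1$ even when $p=1$. We also set
\[
X=K_2+J,\qquad Y=L_1-K_1,\qquad m=b/a,\qquad E=\psi^2J.
\]

Let $\Box=\partial_t-\Delta$, where $\Delta=\partial_s^2+(pa+qb)\partial_s$ on invariant functions. Under Ricci flow,
\begin{equation}\label{basic}
\Box\log\varphi=-\frac{p-1}{\varphi^2},\quad \Box\log\psi=-\frac{q-1}{\psi^2},\quad \Box(f_s)=(\Box f)_s-(pa^2+qb^2)f_s.
\end{equation}
In particular, $\Box\varphi^2=-2(p-1)-4\varphi_s^2$ and $\Box\psi^2=-2(q-1)-4\psi_s^2$. Differentiating once gives
\begin{gather}
\Box a=\Bigl(\frac{2(p-1)}{\varphi^2}-pa^2-qb^2\Bigr)a,\qquad
\Box b=\Bigl(\frac{2(q-1)}{\psi^2}-pa^2-qb^2\Bigr)b,\label{ab}\\
\begin{aligned}
(\Box+2a\partial_s)\varphi_s&=[(p-1)L_1-qb^2]\varphi_s,\\
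(\Box+2b\partial_s)\psi_s&=[(q-1)L_2-pa^2]\psi_s.
\end{aligned}\label{slopes}
\end{gather}
A second differentiation and the product rule give
\begin{align}
\Box K_1&=2(p-1)(a^2Y+L_1K_1)+2K_1^2-2qb^2(K_1+J)-2qJK_2,\label{K1}\\
\Box L_1&=-4a^2Y+2(p-1)L_1^2+2K_1^2+2qJ^2,\label{L1}\\
\Box J&=2J[(p-1)L_1+(q-1)L_2-J]-2a^2X-2b^2(K_1+J)-2K_1K_2,\label{J}\\
\Box X&=2b^2[(q-1)(L_2-K_2)-K_1-J]+2(p-1)JY\label{X}\\
&\qquad+2X[(q-1)L_2-(p+1)a^2+K_2-J-K_1],\notag\\
\Box Y&=2Y[(p-1)L_1-(p+1)a^2]+2qJX+2qb^2(K_1+J).\label{Y}
\end{align}

All our symmetric flows start from metrics smoothly asymptotic at infinity to a cone $\varphi=s$, $\psi=\alpha s$. The decay $|\nabla^j\Rm|=O(s^{-2-j})$ persists on compact time intervals. Hence scale-invariant quantities tend uniformly to their values on the cone as $s\to\infty$. This supplies the condition at infinity whenever we use the maximum principle.

We use Shi's local derivative estimates \cite{Shi}, including the version that holds up to the initial time when the initial curvature has bounded derivatives \cite[Theorem~14.16]{Ch}.

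\subsection{The singular model}
Let $\lambda(u)=1+\log(1+1/u)$. We write $x$ for the time-independent coordinate on $\R^{p+1}$, and $f\asymp f'$ if the ratio lies between positive constants.

\begin{theorem}\label{model}
For every small $\alpha>0$, there is a doubly warped Ricci flow $\gmod(t)$, $t_*\le t<0$, on $\R^{p+1}\times S^q$, asymptotic to the cone above. It extends smoothly to $t=0$ on $\{x\ne0\}$ and has these properties.
\begin{enumerate}
\item[(M1)] $\frac12\le\varphi_s\le1$ and $|\nabla^j\Rm|\le C_j\psi^{-2-j}$. For $x\neq0$, one has $\psi_s>0$ and $X>0$. Moreover, $\psi_{\min}(t)^2=[2(q-1)+o(1)]|t|$.
\item[(M2)] $E\le\alpha^2$, $E\asymp1/\lambda(\psi^2)$, and $|K_1|+|K_2|+L_1+b^2\le C(p,q)J$.
\item[(M3)] Where $\psi\ge3\psi_{\min}$, and so everywhere at $t=0$, one has $m\ge\frac45$ and $\frac13E\le\psi^2/\varphi^2\le\frac43E$.
\item[(M4)] At $t=0$, $\varphi$ and $\psi$ have the asymptotics stated in Theorem~\ref{main}.
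\item[(M5)] In the coordinate $y=|t'|^{-1/2}\varphi(x,t')\,x/|x|$, the flows $|t'|^{-1}\gmod(|t'|t)$ converge locally smoothly to $dy^2+2(q-1)|t|g_{S^q}$, $t<0$, as $t'\nearrow0$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app}. We fix $\alpha$ small in terms of $p$ and $q$. Unless stated otherwise, constants may depend on $\alpha$. They never depend on the parameter $\omega$ introduced next.

\subsection{The regularized metrics}
Let $\beta$ be a nonincreasing cutoff function equal to $1$ on $[0,1]$ and supported in $[0,\pi/2)$. Put
\[
\kappa=\int_0^\infty\beta(z)\cos z\,dz\in(\sin1,1),\qquad \chi(z)=\frac1\kappa\int_0^{\kappa z}\beta(z')\cos z'\,dz'.
\]
Then $\chi$ is concave, $\chi=\kappa^{-1}\sin\kappa z$ on $[0,1]$, $-\chi''\ge c\chi'$ on $[1,2]$, and $\chi=1$ on $[2,\infty)$. Choose a smooth $\varsigma$ with $0\le\varsigma'\le1$, equal to $\frac12$ near $0$ and to $z$ for $z\ge1$.

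Let $\varphi_0,\psi_0$ be the warping functions of $\gmod(0)$. For small $\omega>0$, define $s_0$ by $\psi_0(s_0+\omega/2)=\omega$. For $z=(s-s_0)/\omega\geq0$, put
\[
\varphi=\varphi_0(s_0+\omega\varsigma(z)),\qquad \psi=\chi(z)\,\psi_0(s_0+\omega\varsigma(z)).
\]
This is a smooth metric on $S^p\times\R^{q+1}$, equal to $\gmod(0)$ for $z\ge2$. Let $g_\omega(t)$ be its maximal Ricci flow of bounded curvature. We call $\{\psi=0\}$ the \emph{tip}. Along $g_\omega$, define
\[
\hat t=t+\frac{\omega^2}4,\quad H=\psi^2+\hat t,\quad Q=\frac{HJ}{\psi_s^2}=\frac{H}{m\psi^2},\quad
\theta(H)=\frac{\delta_0H}{\lambda(H)},\quad V=\frac{\theta(H)}{\theta(H)+\psi^2}.
\]

\begin{lemma}\label{initial}
If $\delta_0$ and $\omega$ are small, then at $t=0$,
\begin{gather}
0\le\varphi_s\le1,\qquad0<\psi_s\le1,\qquad H\le2\alpha^2\varphi^2,\qquad R\ge c_0/H,\label{first}\\
X>0,\qquad HK_1<\alpha,\qquad Q<2,\label{second}
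\end{gather}
with $c_0=c_0(p,q)>0$. Moreover, $\psi_s^2\ge V$ and $|\nabla^j\Rm|\le C_jH^{-1-j/2}$.
\end{lemma}

\begin{proof}
For $z\ge2$, one has $H\le\frac54\psi^2$, $R=q(q-1)\psi^{-2}+O(J)$, and $\psi_s^2=mE$. Everything then follows from (M1)--(M3).

For $0\le z\le2$, the same properties show that $\omega^{-2}g_\omega(0)$ has bounded derivatives of curvature. They also show that it converges to the product of $\R^p$ with $dz^2+\chi^2g_{S^q}$, which has positive scalar curvature. Near $z=0$, the function $\varphi$ is constant and $\psi=\omega\chi$. Together with (M3), this gives \eqref{first} and $HK_1=o(1)$.

On $[0,1]$, one has $\omega^2K_2\to\kappa^2$ and $Q=O(\omega/\varphi)\to0$. Also $\psi_s^2\ge\max\{c,1-C\psi^2/\omega^2\}\geq V$, because $\theta=o(\omega^2)$.

On $[1,2]$, the function $\varphi$ is unchanged, $b$ has not decreased, and $\psi\ge\omega\sin1$. Thus $Q\le\frac54\cdot\frac75<2$ and $\psi_s^2\ge c/\lambda(\omega^2)\ge V$. With the subscript $0$ denoting unmodified quantities,
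\[
\psi X=\chi\psi_0X_0+\omega^{-2}\psi_0\,[-\chi''+\omega(a_0-2b_0)\chi']>0,
\]
since $\omega(a_0-2b_0)\to0$.
\end{proof}

\section{Inequalities preserved by the regularized solutions}\label{sec:ineq}

\begin{lemma}\label{preserved}
After decreasing $c_0(p,q)$, inequalities \eqref{first} and \eqref{second} hold as long as $g_\omega(t)$ exists.
\end{lemma}

\begin{proof}
The slope bounds follow from \eqref{slopes} and the boundary values $\varphi_s=0$, $\psi_s=1$ at the tip. Next,
\[
\Box(2\alpha^2\varphi^2-H)\ge1-4(p+1)\alpha^2>0.
\]
Since $\Box(\psi^2+(2q+2)\hat t)\ge0$, the reciprocal of $\psi^2+(2q+2)\hat t$ is a subsolution of $\Box$. Comparing it with $R$ completes the proof of \eqref{first}.

Inequalities \eqref{second} hold near infinity. Suppose one of them becomes an equality at some point, for the first time. Up to that time $m\ge\frac12$, so $J\le2b^2$.

\emph{Case $X=0$.} Here $K_2=-J\le0$, so $R\le q(q-1)L_2+C(p,q)\alpha/H$. Hence $L_2\ge c(p,q)/H$. The point is not on the tip, where $K_2=L_2$. By \eqref{X},
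\[
\Box X\ge2b^2\,[L_2-(2p-1)\alpha/H]>0,
\]
which is impossible at a first zero.

\emph{Case $K_1=\alpha/H$.} The point is not on the tip, where $K_1=-J$. One has $a^2+L_1=\varphi^{-2}\le K_1/8$ and $-JK_2\le a^2b^2$. So \eqref{K1} gives
\[
\Box K_1\le2pK_1^2-2qb^2(K_1-a^2)\le\alpha H^{-2}\bigl(2p\alpha-\tfrac72\psi_s^2\bigr).
\]
But $\Box(\alpha/H)\ge\alpha H^{-2}(1-4\psi_s^2)$, which is strictly larger.

\emph{Case $Q=2$.} Put $\xi=\psi^2/H$. Then
\[
\frac{a_s}a-\frac{b_s}b=(\log Q)_s+2(1-\xi)b,\qquad \Box\log H=\frac{3-2q-4(1-\xi)\psi_s^2}H.
\]
Combining these with \eqref{basic} and \eqref{ab}, we find
\[
(\Box-d\,\partial_s)\log Q=\frac{2(p-1)}{\varphi^2}-\frac{2q-3}H-4(1-\xi)\Bigl(K_2+\frac{2\psi_s^2}H\Bigr),
\]
where $d=(\log Q)_s+4(1-\xi)b+2b_s/b$. When $Q=2$, the last parenthesis equals $X\ge0$, so the right side is negative. This contradicts the maximum principle. The argument also applies on the tip, where $Q$ is smooth and even and $d\,\partial_s$ becomes $2\partial_s^2$.
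\end{proof}

In particular,
\begin{equation}\label{lower-order}
0\le a\le2\psi/H,\qquad 0\le J\le 2/H,\qquad a^2+L_1\le2\alpha^2/H,\qquad K_2\ge-2/H.
\end{equation}

\begin{lemma}\label{crude}
Along $g_\omega(t)$, one has $|\nabla^j\Rm|\le C_j\psi^{-2-j}$.
\end{lemma}

\begin{proof}
On a compact time interval, let $\Gamma=1+\sup\psi^2|\Rm|<\infty$. Since $|\nabla\psi|\le1$ and $|\partial_t\psi^2|\le C\Gamma$, the function $\psi$ varies by a bounded factor on parabolic balls of radius $c\psi\Gamma^{-1/2}$. Shi's estimates give $|\nabla^j\Rm|\le C_j\Gamma^{1+j/2}\psi^{-2-j}$.

We know that $0\leq a,b\le1/\psi$, and that $L_1,L_2,J$ are $O(\psi^{-2})$. Average $K_1=-a_s-a^2$ and $K_2=-b_s-b^2$ over an outward radial segment of length $\psi\Gamma^{-3/4}$. Using the bound on $\nabla\Rm$, we get $|K_i|\le C\Gamma^{3/4}\psi^{-2}$. Hence $\Gamma\le C\Gamma^{3/4}$.
\end{proof}

\section{The barrier for the slope}\label{sec:slope}

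\subsection{The formal picture}
Because $\psi_s>0$, we may regard $v=\psi_s^2$ as a function of $u=\psi^2$ and $t$. One has $(\Box+2b\partial_s)u=-2(q-1)$, so \eqref{slopes} becomes
\begin{equation}\label{v}
\begin{gathered}
v_t=\cF[v]-2pa^2v,\\
\cF[v]=4uvv_{uu}-2uv_u^2+2(q-1)\Bigl(v_u+\frac{v(1-v)}u\Bigr).
\end{gathered}
\end{equation}
Without the term $-2pa^2v$, this is the equation of \cite{ACK}, whose matched asymptotics motivate our barrier.

In the outer and parabolic regions $v$ is small, and $uv$ is approximately a function of $u+2(q-1)t$. Initially that function is comparable to $u/\lambda(u)$. The approximation fails at $u\sim t/|\log t|$, where a Bryant soliton raises $v$ to $1$. The function $V$ imitates all three regions. Only its form is taken from this heuristic.

\subsection{The subsolution}

\begin{theorem}\label{barrier}
If $\delta_0$ is small, then $v\ge V$ along $g_\omega(t)$.
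\end{theorem}

\begin{proof}
Direct differentiation gives $1\le H\theta'/\theta\le2$ and $H^2(\log\theta)''\ge-3$. Write $V=e^\ell/(1+e^\ell)$ with $\ell=\log\theta(H)-\log u$. Then $|\ell_u|\le1/u$ and $\ell_{uu}\ge u^{-2}-3H^{-2}$. Therefore
\begin{align*}
\frac{V_t-\cF[V]}{V(1-V)}
&=(3-2q)\frac{\theta'}\theta-4uV\Bigl[\ell_{uu}+\frac{1-3V}2\,\ell_u^2\Bigr]\\
&\le-\frac1H+\frac{12uV}{H^2}\le-\frac1{2H},
\end{align*}
because $uV\le\theta\le\delta_0H$.

Thus $V$ is a subsolution of \eqref{v}, with $a$ regarded as a given coefficient, provided $4pHa^2\le1-V$. If $u\ge\theta$, then $1-V\ge\frac12$ and $Ha^2\le2\alpha^2$. If $u\le\theta$, then $1-V\ge u/(2\delta_0H)$ and $Ha^2\le4u/H$. So the condition holds in both cases.

We have $v\ge V$ at $t=0$, at $u=0$, and near infinity. The difference $v-V$ satisfies a linear parabolic inequality. The only singular part of its zeroth-order coefficient is $2(q-1)(1-v-V)/u$, which is negative near $u=0$. The maximum principle applies.
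\end{proof}

\subsection{Uniform curvature bounds}

\begin{lemma}\label{curv}
The flow $g_\omega(t)$ exists for all $t\ge0$ and satisfies
\[
|K_1|\le C/H,\qquad|\nabla^j\Rm|\le C_j\,\theta(H)^{-1-j/2}.
\]
The region enclosed by an orbit $S^p\times S^q$ has diameter at most $C\bigl(\varphi+\psi\sqrt{\lambda(\psi^2)}\bigr)$, evaluated on that orbit.
\end{lemma}

\begin{proof}
Lemma~\ref{crude} and the doubling-time estimate give $|\Rm|\le C/H$ where $\psi^2\ge\hat t$ or $t\le c\omega^2$. At any other point off the tip, a backward parabolic ball of radius $c\psi$ lies in $\{t>0\}$. By Lemma~\ref{crude} it has bounded geometry at that scale, so linear interior gradient estimates apply there.

Applied to \eqref{ab}, with $a\le2\psi/H$, they give $|a_s|\le C/H$. Hence $|K_1|\le C/H$. Next, $f=1-\psi_s$ satisfies
\[
(\Box+2b\partial_s)f=-(q-1)\psi_s(1+\psi_s)\psi^{-2}f+pa^2\psi_s.
\]
Theorem~\ref{barrier} gives $0\le f\le1-v\le\psi^2/\theta$. So $|f_s|\le C\psi/\theta$, and $L_2+|K_2|\le C/\theta$. With \eqref{lower-order}, this bounds $\Rm$. Long-time existence and the derivative bounds follow.

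Finally, $v\ge c/\lambda(\psi^2)$, so the distance $\int d\psi/\sqrt v$ to the tip is at most $C\psi\sqrt{\lambda(\psi^2)}$. Both $\varphi$ and $\psi$ are monotone in $s$, and the diameter bound follows.
\end{proof}

\section{Barriers without symmetry}\label{sec:nosym}

\subsection{A comparison principle}
Let $\bar g(t)$ be a family of metrics on a closed manifold, with defect $\cE=\partial_t\bar g+2\Rc(\bar g)$. Let $\hat g=\bar g+h$ solve the Ricci--DeTurck equation with background $\bar g$. A Ricci flow is recovered from $\hat g$ by integrating a vector field of the form $\hat g^{-1}*\hat g^{-1}*\nabla h$. Norms and derivatives refer to $\bar g$.

We use the following standard regularity theory \cite{Shi,Sim}, \cite[Appendix~A]{BK}. There is $\varepsilon_0(n)>0$ such that the solution continues while $|h|\le\varepsilon_0$ and $\bar g$ remains smooth. If $\Rm$, $\cE$, and their derivatives are bounded at scale $r$ on a parabolic ball of radius $r$, then so are the derivatives of $h$ on a smaller ball. If also $\cE=0$ there, then $r^j|\nabla^jh|\le C_j\sup|h|$. These estimates hold up to the initial time once the scaled $C^{j+2}$ norm of the data is added.

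Let $\Lambda$ be the largest eigenvalue of $\Rm$ acting on symmetric two-tensors, with the convention $\Rm(\bar g)=\Rc$. Put
\[
\cN[F]=|\Rm|F^2+F|\nabla^2F|+|\nabla F|^2.
\]

\begin{lemma}\label{compare}
There is $C_n$ such that $|h|$ cannot first touch a smooth function $0<F\le\varepsilon_0$ from below, after the initial time, at a point where
\begin{equation}\label{super}
\Box F>2\Lambda F+C_n(\cN[F]+|\cE|).
\end{equation}
\end{lemma}

\begin{proof}
The Ricci--DeTurck equation gives
\begin{multline*}
(\partial_t-\hat g^{ij}\nabla_i\nabla_j)|h|^2\le-(2-C|h|)\,\hat g^{ij}\langle\nabla_ih,\nabla_jh\rangle\\
+4\Lambda|h|^2+C|\Rm||h|^3+C|\cE||h|.
\end{multline*}
By Kato's inequality, wherever $h\ne0$,
\[
(\partial_t-\hat g^{ij}\nabla_i\nabla_j)|h|\le2\Lambda|h|+C\bigl(|\Rm||h|^2+\bigl|\nabla|h|\bigr|^2+|\cE|\bigr).
\]
At a first contact, $\nabla|h|=\nabla F$, and the left side is at least $\Box F-CF|\nabla^2F|$.
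\end{proof}

\subsection{After the singular time}
The bound $|\Rm|\le C|\log t|/t$ alone would allow perturbations to grow faster than any power of $t$. We therefore measure them against the scalar curvature. This device is due to Anderson and Chow \cite{AC}. It was used for flows through singularities in \cite{BK}, and for forward evolutions like ours in \cite{C18}.

\begin{lemma}\label{AC}
Along $g_\omega(t)$, one has $\Lambda\le|\Rc|^2/R+C/H$.
\end{lemma}

\begin{proof}
Let $\Rm_0$ be the algebraic curvature tensor obtained by keeping $L_2$, replacing $K_2$ by $K=\max\{K_2,0\}$, and discarding the other curvatures. By \eqref{lower-order} and Lemma~\ref{curv}, $|\Rm-\Rm_0|\le C/H$. Since $|\Rm_0|\le CR_0$ and $R\ge c_0/H$, it follows that $|\Rm|+1/H\le CR$.

Put $l=(q-1)L_2\geq0$. Off-diagonal tensors have nonpositive eigenvalues under $\Rm_0$. On diagonal tensors, the largest eigenvalue $\Lambda_0$ is the larger root of $\Lambda_0(\Lambda_0-l)=qK^2$. If $R_0>0$, then
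\[
\mu:=\frac{|\Rc_0|^2}{R_0}=\frac{qK^2+(K+l)^2}{2K+l}=l+\frac{(q+1)K^2}{2K+l}.
\]
By Cauchy--Schwarz, $(2K+l)^2\le(1+1/q)[qK^2+(K+l)^2]$. So $\mu(\mu-l)\ge qK^2$, and $\mu\geq\Lambda_0$. Thus $R_0\Lambda_0\le|\Rc_0|^2$ in all cases, and
\[
R\Lambda-|\Rc|^2\le C(|\Rm|+1/H)/H\le CR/H.\qedhere
\]
\end{proof}

\begin{lemma}\label{after}
There are $\gamma\ge5$ and smooth functions $\Theta^+\ge cH^{\gamma-1}$ along $g_\omega(t)$ such that, where $H\le1$,
\[
\Box\Theta^+\ge(2\Lambda+H^{-1})\Theta^+,\qquad\cN[\Theta^+]\le CH^{-1}\Theta^+,\qquad\Theta^+\le C.
\]
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing $\Upsilon$ equal to $2$ on $[0,1]$ and to the identity on $[3,\infty)$. Put
\[
\tilde H=\hat t\,\Upsilon(\psi^2/\hat t)+B\hat t,\qquad\Theta^+=R\tilde H^\gamma.
\]
The gradient of $\tilde H$ is supported where $\psi^2\ge\hat t$. There $|\nabla R|/R\le C/\psi$, by Lemma~\ref{crude}. With $C$ independent of $B\ge3$,
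\[
\Box\tilde H\ge B-C,\qquad|\nabla\tilde H|^2\le C\tilde H,\qquad|\nabla\tilde H||\nabla R|\le CR,\qquad\tilde H\le2BH.
\]
If $B$ is large compared with $\gamma$, then
\[
\frac{\Box\Theta^+}{\Theta^+}\ge\frac{2|\Rc|^2}R+\frac{\gamma(B-C\gamma)}{\tilde H}\ge\frac{2|\Rc|^2}R+\frac\gamma{4H}.
\]
Choose $\gamma$ large according to Lemma~\ref{AC}, and then choose $B$. This gives the first inequality.

Where $H\le1$, one has $\theta\ge cH^2$ and $|\nabla^2\tilde H|\le C$. Lemma~\ref{curv} then gives $\Theta^+\le CH^{\gamma-2}$ and $\cN[\Theta^+]\le CH^{-4}(\Theta^+)^2$. The other two inequalities follow.
\end{proof}

\subsection{Before the singular time}

\begin{lemma}\label{before}
Given $\nu>0$, put $\Theta^-=(\varphi^2+\psi^2)^{\nu+2}\psi^{-4}$ along $\gmod(t)$. Then $\Theta^-\le C\psi^{2\nu}\lambda(\psi^2)^{\nu+2}$. If $D$ is large and $r_*$ and $|t|$ are small, then on $\{|x|\le r_*,\ \varphi\ge D|t|^{1/2}\}$,
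\[
\Box\Theta^-\ge(2\Lambda+\psi^{-2})\Theta^-,\qquad\cN[\Theta^-]\le C\psi^{-2}\Theta^-.
\]
\end{lemma}

\begin{proof}
By (M2), (M3), and the monotonicity of $\varphi$ in $s$, one has $\varphi^2\le C\psi^2\lambda(\psi^2)$ everywhere. This proves the first claim. By \eqref{basic} and (M2),
\[
\psi^2\frac{\Box\Theta^-}{\Theta^-}\ge4(q-1)-C_\nu\Bigl(E+\frac{\psi^2}{\varphi^2}\Bigr),\qquad2\psi^2\Lambda\le2(q-1)+CE.
\]
On the given set, $E$ is as small as we wish. So is $\psi^2/\varphi^2$: it is at most $\frac43E$ if $\psi\ge3\psi_{\min}$, and at most $C/D^2$ otherwise. Finally, $|\nabla^j\Theta^-|\le C\psi^{-j}\Theta^-$ for $j=1,2$, and $\Theta^-$ is bounded.
\end{proof}

\section{Construction of the solution}\label{sec:limit}

We first prove Theorem~\ref{main} for a single sphere $S$.

\subsection{The background and the growing modes}
On the cylinder $dy^2+2(q-1)g_{S^q}$, consider the operator
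\[
\cL=\Delta-\tfrac12\,y\cdot\nabla+2\,\Rm
\]
on symmetric two-tensors. It is self-adjoint with discrete spectrum for the $L^2$ norm $\|\cdot\|$ with weight $e^{-|y|^2/4}$. An eigenbasis consists of products of Hermite polynomials of degree $d$ with sections over $S^q$. The corresponding eigenvalues are at most $1-d/2$.

Fix $\nu\ge\max\{\gamma,N\}$ with $-\nu$ not in the spectrum. Let $\cU$ be the finite-dimensional space on which $\cL+\nu$ is positive, and let $\Pi$ be the projection onto it. Its elements have degree less than $2\nu+2$ in $y$. So every $k\in\cU$ satisfies
\begin{equation}\label{modes}
|k|\le C_1\|k\|\,\Theta_\infty,\qquad\Theta_\infty=\lim_{t\nearrow0}|t|^{-\nu}\Theta^-=\frac{(|y|^2+2(q-1))^{\nu+2}}{4(q-1)^2}.
\end{equation}
Fix $\sigma>0$ so that $\cT=e^{\sigma(\cL+\nu)}$ satisfies $\|\cT k\|\ge3\|k\|$ on $\cU$.

Take $D$ and a small $r_*$ from Lemma~\ref{before}. Using the framing, identify a neighborhood of $S$ with $\{|x|<3r_*\}\times S^q$. Let $\zeta$ be a cutoff function supported there and equal to $1$ for $|x|\le2r_*$. For any fixed metric $g_M$ on $M$, set
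\[
\bar g(t)=\zeta\gmod(t)+(1-\zeta)g_M,\qquad\bar g_\omega(t)=\zeta g_\omega(t)+(1-\zeta)g_M.
\]
The first family is defined on $M$ for $t<0$. The second is defined for $t\ge0$ on the capped manifold $M'_\omega\cong M'$. We replace $\Theta^\pm$ by $\zeta\Theta^\pm+1-\zeta$.

Call $\{|x|\le r_*\}$, or its capped version, the \emph{core}. In the core, $\cE=0$. Outside it, the backgrounds, their defects, and $\log\Theta^\pm$ are uniformly bounded with all derivatives for small $|t|$.

\subsection{Choosing the initial metric}
We cancel the growing modes by a topological argument, as is done for other singularities in \cite{AIK,St}. Let $\delta>0$ be small, and put $\eta=\delta e^{-\sigma(1+\nu)}/(4C_1)$. Given $t_-<0$ close to $0$, let $t_j=e^{-j\sigma}t_-$.

Let $\zeta_-$ be a cutoff function of $y$ whose radius tends to infinity as $t_-\nearrow0$. We let it do so slowly enough that the convergence in (M5) and \eqref{modes} is uniform on the support of $\zeta_-$. If $h$ is a Ricci--DeTurck perturbation of $\bar g$, let $k_j$ be the tensor $|t_j|^{-1-\nu}h(t_j)$, written in the coordinate $y$ of time $t_j$. Put $U_j=\Pi(\zeta_-k_j)$.

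For $P\in\cU$ with $\|P\|\le2\eta$, prescribe $h(t_-)$ by $k_0=\zeta_-P$. Then $|h(t_-)|<\delta\Theta^-$, and $P\mapsto U_0$ is a linear map close to the identity. Call the solution \emph{controlled} on a time interval if
\begin{equation}\label{controlled}
|h|\le\delta\Theta^-\quad\text{wherever }\varphi\le D|t|^{1/2}.
\end{equation}

While the solution is controlled, it satisfies
\begin{equation}\label{global}
|h|\le2\delta\Theta^-\quad\text{on all of }M,
\end{equation}
and so it can be continued. To see this, apply Lemma~\ref{compare} to $F=\delta(2-t/t_-)\Theta^-$. In the rest of the core, \eqref{super} holds for small $\delta$ by Lemma~\ref{before}. Outside the core, it holds when $|t_-|\ll\delta$, because $F_t$ then dominates.

\begin{lemma}\label{step}
If $|t_-|$ is small, the following holds for all $j$ and $P$. Suppose the solution is controlled on $[t_-,t_j]$ and $\|U_j\|\le\eta$. Then it is controlled on $[t_-,t_{j+1}]$, and $\|U_{j+1}-\cT U_j\|\le\eta$.
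\end{lemma}

\begin{proof}
Suppose there is a sequence of counterexamples with $t_-\nearrow0$. Let $t'\in[t_j,t_{j+1}]$ be the largest time up to which the solution is controlled. Rescale by $|t_j|^{-1}$ and divide $h$ by $|t_j|^\nu$.

By \eqref{global}, the resulting tensors are locally uniformly bounded, while $|h|\to0$ locally in $y$. By (M5) and the regularity theory, a subsequence converges smoothly to a solution of the linearized equation on the shrinking cylinder. In similarity variables, with $\tau=-\log|t|$, the limit satisfies
\[
k_\tau=(\cL+\nu)k,\qquad|k|\le2\delta\Theta_\infty.
\]
Since $k$ grows polynomially, it is given by its eigenfunction expansion.

If $j$ stays bounded, then $k$ starts in $\cU$ and stays there. If $j\to\infty$, then $k$ is ancient with bounded norm, so its decaying modes vanish. In both cases $k(\tau)\in\cU$. By dominated convergence, $k(0)=\lim U_j$.

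For $0\le\tau\le\sigma$, estimate \eqref{modes} now gives $|k|\le\frac14\delta\Theta_\infty$. So \eqref{controlled} is eventually strict at $t'$, which forces $t'=t_{j+1}$. Then $U_{j+1}\to k(\sigma)=\cT k(0)$, a contradiction.
\end{proof}

\begin{lemma}
For some $P$, the solution is controlled on $[t_-,0)$.
\end{lemma}

\begin{proof}
Let $\cO_0=\{P:\|U_0\|<\eta\}$ and $\cO_{j+1}=\{P\in\cO_j:\|U_{j+1}\|<\eta\}$. We claim that on $\overline{\cO_j}$ the solution is controlled up to $t_j$, that $\|U_j\|=\eta$ on $\partial\cO_j$, and that $\deg(U_j,\cO_j,0)=1$.

This holds for $j=0$. Assume it for $j$. By Lemma~\ref{step}, $U_{j+1}$ is defined and continuous on $\overline{\cO_j}$. On $\partial\cO_j$, one has $\|\cT U_j\|\ge3\eta$ and $\|U_{j+1}-\cT U_j\|\le\eta$. Hence $\overline{\cO_{j+1}}\subset\cO_j$, and the claim for $j+1$ follows by homotopy and excision.

The sets $\overline{\cO_j}$ are therefore nonempty, compact, and nested. Take $P$ in their intersection.
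\end{proof}

Fix this $P$. By \eqref{global} and the regularity theory, $\hat g(t)$ converges locally smoothly on $M^\circ$ to a metric $g_0=\bar g(0)+h(0)$. It has the asserted profile, by (M4) and Lemma~\ref{before}. Also $\psi^j|\nabla^jh|\to0$ as $\psi\to0$. So $\hat g$ has the same cylindrical blow-up as $\gmod$, and its curvature is comparable to $\psi^{-2}$ near $S\times\{0\}$.

Let $g^-(t)=\Phi_t^*\hat g(t)$ be the associated Ricci flow. The vector field generating $\Phi_t$ is smooth on $M^\circ$ up to $t=0$. Thus every trajectory either converges to a point of $M^\circ$ or approaches $S$. Following the trajectories of the first kind backward defines $\iota^-$. Along the others, the curvature blows up.

\subsection{Subsequential convergence of the regularized solutions}
On $M'_\omega$, let $h_\omega(0)$ be $h(0)$ multiplied by a cutoff function that vanishes where $\psi\le2\omega$ and equals $1$ outside $\{\psi\le3\omega\}$. Since $\nu\ge\gamma$, Lemmas~\ref{after} and~\ref{before} give $|h_\omega(0)|<C_2\delta\Theta^+$, with $C_2$ independent of $\delta$ and $\omega$.

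Solve the Ricci--DeTurck equation with background $\bar g_\omega$, and compare $|h_\omega|$ with
\[
F=C_2\delta\,(1+t/t_+)\,\Theta^+.
\]
If $\delta$ was chosen small enough, \eqref{super} holds in the core by Lemma~\ref{after}. It holds outside the core if $t_+\ll\delta$. Hence all these solutions exist on $[0,t_+]$, with $|h_\omega|\le\varepsilon_0$.

Let $G_\omega(t)$ be the associated Ricci flows, with $G_\omega(0)=\bar g_\omega(0)+h_\omega(0)$. Lemma~\ref{curv} and the regularity theory give
\[
|\nabla^j\Rm(G_\omega)|\le C_j\bigl(|\log t|/t\bigr)^{1+j/2}.
\]
On each compact subset of $M^\circ$, one has $G_\omega(0)=g_0$ for small $\omega$. On such a set, the metrics and the DeTurck vector fields are uniformly smooth up to $t=0$.

Given $\varepsilon>0$, choose an orbit on which $\varphi+\psi\sqrt{\lambda(\psi^2)}<\varepsilon$ at $t=0$. Let $M_\varepsilon\subset M^\circ$ be the compact region outside it. For $t$ and $\omega$ small in terms of $\varepsilon$, the metric $G_\omega(t)$ is as close as we wish to $g_0$ on $M_\varepsilon$, and the DeTurck diffeomorphisms barely move $\partial M_\varepsilon$. That boundary has intrinsic diameter at most $C\varepsilon$. By Lemma~\ref{curv}, so does $M'_\omega\setminus M_\varepsilon$. Consequently,
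\begin{equation}\label{GH}
d_{GH}\bigl((M'_\omega,G_\omega(t)),\ \overline{(M^\circ,g_0)}\bigr)\le C\varepsilon.
\end{equation}
The same argument, using $\varphi_s\ge\frac12$, proves Gromov--Hausdorff convergence of $g^-(t)$.

At a fixed small time, the metrics $G_\omega$ have bounded curvature and diameter, and volume bounded below. By Hamilton's compactness theorem \cite{Ha}, along a subsequence there are diffeomorphisms $\Psi_\omega:M'\to M'_\omega$ such that $\Psi_\omega^*G_\omega$ converges smoothly to a Ricci flow $g^+$ on $M'\times(0,t_+]$. We may also assume that $G_\omega\to G$ locally smoothly on $M^\circ\times[0,t_+]$, where $G(0)=g_0$.

On compact subsets of $M^\circ$, the maps $\Psi_\omega^{-1}$ are local isometries between smoothly convergent metrics. So they subconverge to a map $\iota^+$ with $(\iota^+)^*g^+=G$. It is injective, because the $G_\omega(t_+)$-distance between distinct points of $M^\circ$ stays bounded below. The curvature bound and \eqref{GH} pass to the limit.

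For several spheres, use one model near each $S_i$, all singular at $t=0$. Choose one $\nu$ for all of them, and let $\cU$ be the direct sum of the spaces $\cU_i$. The argument is otherwise unchanged. This proves Theorem~\ref{main}.\qed

\appendix
\section{Formation of the model singularity}\label{app}

We prove Theorem~\ref{model}. Start the flow from
\[
\varphi=s,\qquad\psi=\sqrt{1+\alpha^2s^2}.
\]
By \eqref{slopes}, $\varphi_s\le1$ is preserved. As long as $J>0$, the ratios
\[
f_1=X/b^2-1,\qquad f_2=Y/b^2,\qquad f_3=L_1/J
\]
are smooth even functions of $s$, because $X$ and $Y$ vanish at $s=0$. Initially, and at infinity, $f=(f_1,f_2,f_3)=0$ and $E=\alpha^2$. In this appendix, the constants in $O(\cdot)$ depend only on $p$ and $q$.

\begin{lemma}
Fix a small $\varepsilon=\varepsilon(p,q)\le\frac1{20}$. If $\alpha$ is small, then $J>0$, $|f_i|<\varepsilon$, $m<2$, and $E\le\alpha^2$ as long as the flow exists.
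\end{lemma}

\begin{proof}
Consider an initial time interval on which $J>0$ and $|f_i|\le\varepsilon$. The definitions give
\begin{gather*}
b^2=mJ,\qquad K_1=(f_3-mf_2)J,\qquad K_2=(m+mf_1-1)J,\\
a_s/a=-a-(f_3-mf_2)b,\qquad b_s/b=a-(2+f_1)b.
\end{gather*}
Hence, at each fixed time,
\begin{equation}\label{m}
\frac{dm}{d\log\psi}=2-(2+f_1+mf_2-f_3)\,m,\qquad m|_{s=0}=0.
\end{equation}
It follows that $m<2$. So $b^2$, $K_1$, $K_2$, and $L_1$ are $O(J)$.

From \eqref{basic} and \eqref{ab},
\begin{gather*}
\Box\log E=2(p-1)L_1+2K_1+K_1^2/a^2-2(2+f_1)J+[(2+f_1)^2-2q]b^2,\\
(\log E)_s=O(|f|)\,b.
\end{gather*}
Therefore
\begin{equation}\label{E}
\Box\frac1E=\frac{4+2(q-2)m+O(|f|)}{\psi^2}.
\end{equation}
The right side is positive, so $E\le\alpha^2$. It is bounded while the flow is smooth, so $J$ cannot reach zero.

By \eqref{ab} and \eqref{J},
\[
\frac{\Box b^2}{b^2}=\frac{4(q-1)}{\psi^2}-2(p+1)a^2+O(J),\qquad\frac{\Box J}J=\frac{2(q-1)}{\psi^2}+O(J).
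\]
By \eqref{L1}, $\Box L_1=O(J^2)$. When we form the quotients $f_1$ and $f_2$ using \eqref{X} and \eqref{Y}, the unbounded terms $2(p+1)a^2$ cancel. We obtain
\begin{equation}\label{f}
(\Box-d_i\partial_s)f_i=\frac{-c_if_i+O(E)}{\psi^2},
\end{equation}
with $c_1=c_3=2(q-1)$, $c_2=4(q-1)$, $d_1=d_2=4b_s/b$, and $d_3=2J_s/J$. At $s=0$, the term $4(b_s/b)\partial_s$ becomes $4\partial_s^2$, so the maximum principle applies there too. If $\alpha^2\ll\varepsilon$, then no $f_i$ can reach $\pm\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
The lemma gives $|\Rm|\le C\psi^{-2}$ and
\[
\partial_t\psi^2=-2(q-1)+O(E)\le-1,\qquad\partial_t\log\varphi=[q+O(\varepsilon)]J>0.
\]
So the flow becomes singular in finite time, exactly when $\psi_{\min}$ reaches zero. Translate that time to $0$. Shi's estimates bound $\psi^{2+j}\nabla^j\Rm$. Also
\begin{equation}\label{phi}
1-\varphi_s^2=\frac{mf_3}{1+mf_3},\qquad\frac{\psi^2}{\varphi^2}=\Bigl(\frac1m+f_3\Bigr)E.
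\end{equation}
Integrating \eqref{m} gives $m\ge(1-\psi_{\min}^2/\psi^2)/(1+2\varepsilon)$. This proves (M3) and $\varphi_s\ge\frac12$.

By \eqref{basic}, $\Box\lambda(\psi^2)=2(q-1)\psi^{-2}+O(1)$. Comparison with \eqref{E} on our finite time interval gives $c\lambda-C\le1/E\le C\lambda$. Since also $1/E\ge\alpha^{-2}$, we obtain (M2). In particular, $E\to0$ as $\psi\to0$, which completes (M1).

After rescaling by $|t'|^{-1}$ about $x=0$, the quantities $\psi_s$, $K_1$, $K_2$, $L_1$, and $J$ tend to zero locally uniformly. All derivatives of curvature stay bounded. This proves (M5).

By (M2), (M3), and monotonicity in $s$, we have $\varphi^2\le C\psi^2\lambda(\psi^2)$. Since $\varphi$ increases with time, $\psi$ stays away from zero at each $x\ne0$. So the flow extends smoothly to $t=0$ there. Since $\psi$ decreases with time, $\psi(x,0)\to0$ as $x\to0$.

It remains to prove (M4). One has $(\Box-d_i\partial_s)\psi=[-(q-1)+O(E)]/\psi$. By \eqref{f} and (M2), for each $\varepsilon'>0$ there is $C'$ such that $\varepsilon'+C'\psi$ is an upper barrier for $\pm f_i$. Thus $f\to0$ as $\psi\to0$.

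By \eqref{ab} and \eqref{m}, $\Box m=[2(q-1)m+O(E)]/\psi^2$. So \eqref{E} gives
\[
\Bigl|\Box\Bigl(\frac1E-\frac{q-2}{q-1}\,m-\frac2{q-1}\,\lambda(\psi^2)\Bigr)\Bigr|\le\frac{\varepsilon'}{\psi^2}+C(\varepsilon').
\]
Comparing with $\pm[\varepsilon'\lambda(\psi^2)+C'(1+t-t_*)]$, we conclude that
\[
E=[1+o(1)]\,\frac{q-1}{4|\log\psi|}\qquad(\psi\to0).
\]
At $t=0$, equations \eqref{m} and \eqref{phi} show that $m\to1$ and $\varphi_s\to1$ as $\psi\to0$. Integrating $\psi_s^2=mE$ now yields (M4).
\end{proof}

\end{document}
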